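\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Birational automorphism groups of hypersurfaces]{Birational automorphism groups of singular plane curves and hypersurfaces}
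\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E07; Secondary 14H37, 14H50, 14J50, 14J70}
\keywords{birational automorphisms, plane curves, Fermat hypersurfaces, semi-abelian varieties}

\begin{abstract}
We prove that a complex projective variety of general type of dimension $n$ and sufficiently large degree $d$, with arbitrary singularities, has at most $(n+2)!\,d^{n+1}$ birational automorphisms, and that only the Fermat hypersurface attains this bound. If it has at least $\eps d^{n+1}$ birational automorphisms, then it is birational to a divisor in a semi-abelian variety, on which a subgroup of bounded index acts by translations. Both results rest on an extension theorem: birational automorphisms of a hypersurface of large canonical volume extend to a cover of projective space of bounded degree.
\end{abstract}

\maketitle

\section{Background and Introduction}

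The problem of bounding the symmetries of a variety by its numerical invariants goes back to Hurwitz \cite{Hu}. His bound for curves was extended to surfaces by Xiao \cite{X}, and to all varieties of general type by Hacon, McKernan and Xu \cite{HMX}. For such a variety $X$ of dimension $n$ and degree $d$, their results give $|\Bir(X)|\le c_nd^{n+1}$ with a constant $c_n$. They determine neither the best constant nor the varieties whose groups have this order of magnitude.

Much more is known for smooth hypersurfaces. Harui \cite{H} classified the groups acting on smooth plane curves of degree $d\ge4$ and determined the curves with more than $d^2$ automorphisms for $d\ge60$. He showed that the Fermat curve, with $6d^2$ automorphisms, is the most symmetric one for $d\ne4,6$; see also Pambianco \cite{P}. In higher dimension, after earlier work of Howard and Sommese \cite{HS}, it was proved by Esser and Li \cite{EL} and by Yang, Yu and Zhu \cite{YYZ} that the Fermat hypersurface is the most symmetric smooth hypersurface of degree $d\ge3$, apart from finitely many pairs $(n,d)$.

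These works all start from the fact that the automorphisms in question are linear \cite{MM}, and then use the theory of finite linear groups. That starting point is lost for singular hypersurfaces, since every variety is birational to one. Bradley and D'Souza \cite{BD} bounded automorphism groups of singular plane curves by the degree and the number of singular points, and Szab\'o \cite{Sz} gave polynomial bounds in all dimensions. We know of no sharp bound or structure theorem for birational automorphisms in the singular case, even for plane curves. We therefore consider the following questions.

\medskip
\noindent\textbf{Problem.} Let $X$ be a projective variety of general type of dimension $n$ and degree $d$, with arbitrary singularities.

\noindent(1) Find a substitute for the linearity of automorphisms.

\noindent(2) Find the maximum of $|\Bir(X)|$ and the varieties attaining it.

\noindent(3) Describe $X$ and $\Bir(X)$ when $|\Bir(X)|$ is comparable to $d^{n+1}$.
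\medskip

Theorems \ref{thm:main1}, \ref{thm:main2} and \ref{thm:main3} answer these questions for large $d$, the first under the assumption that the canonical volume is comparable to $d^{n+1}$. The Fermat hypersurface turns out to be the most symmetric of all varieties of general type of its dimension and degree. Its competitors, however, are of a new kind: they include divisors in abelian varieties as well as in tori.

The idea is to recover an ambient variety from the function field of $X$. We show that the coordinate functions and all their transforms under $\Bir(X)$ satisfy relations of bounded degree, which define a variety of dimension $n+1$. This builds on the principle of Castelnuovo and Halphen that curves of large genus lie on surfaces of small degree (see \cite{Ha}). Passing from a sequence of finite groups to an algebraic group is an idea of Larsen and Pink \cite{LP}, and we use ultraproducts for this as in \cite{Hr} and \cite{BGT}. Applying B\'ezout's theorem to translates of a divisor comes from \cite{CS} and \cite{Sz}. Estimating orders of vanishing by derivations is a standard device of transcendence theory \cite{BM}. Our proof gives no explicit value for the degree from which the results hold.

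\section{Main results}

We denote by $\vol(X)$ the volume of the canonical divisor of a resolution of $X$. It is positive exactly when $X$ is of general type, and then $\Bir(X)$ is finite. For a curve of geometric genus $g\ge2$ it equals $2g-2$. A variety of dimension $n$ and degree $d$ has $\vol(X)\le d^{n+1}$ (Lemma \ref{lem:volume}).

\begin{thm}\label{thm:main1}
For every $n\ge1$ and $\eps>0$ there are constants $d_0$ and $J$ with the following property. Let $X\subset\PP^{n+1}$ be an irreducible hypersurface of degree $d\ge d_0$ with $\vol(X)\ge\eps d^{n+1}$.
\begin{itemize}
\item[\textup{(i)}] There are a smooth projective variety $Y$ of dimension $n+1$, a dominant rational map $\pi:Y\dashrightarrow\PP^{n+1}$ of degree at most $\eps^{-1/n}$, and a prime divisor $X'\subset Y$ mapped birationally onto $X$ by $\pi$, such that the action of $\Bir(X)$ on $X'$ extends to a regular action on $Y$.
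\item[\textup{(ii)}] $\Bir(X)$ has a normal abelian subgroup of index at most $J$.
\end{itemize}
In particular, if $\eps>2^{-n}$, then $\Bir(X)$ lifts to a group of Cremona transformations of $\PP^{n+1}$ preserving $X$.
\end{thm}

Let $F_d^n\subset\PP^{n+1}$ be the Fermat hypersurface $x_0^d+\dots+x_{n+1}^d=0$. The group $(\ZZ/d\ZZ)^{n+1}\rtimes S_{n+2}$ acts on it. Our second result is the sharp bound, together with a gap below it.

\begin{thm}\label{thm:main2}
For every $n\ge1$ and $\eta>0$ there is a constant $d_0$ with the following property. Let $X\subset\PP^N$ be a variety of general type of dimension $n$ and degree $d\ge d_0$. Then
\[ |\Bir(X)|\le(n+2)!\,d^{n+1}, \]
with equality if and only if $X$ is projectively equivalent to $F_d^n$ in a linear subspace $\PP^{n+1}$. Moreover, if
\[ |\Bir(X)|>\left(\tfrac23+\eta\right)(n+2)!\,d^{n+1}, \]
then $X$ is birational to $F_k^n$ for some $k\le d$.
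\end{thm}

A \emph{semi-abelian variety} is an extension of an abelian variety by a torus. An \emph{affine automorphism} is a group automorphism followed by a translation. For a prime divisor $X$ in a semi-abelian variety of dimension $m$, we write $(X^m)$ for the number of common points of $m$ general translates of $X$.

\begin{thm}\label{thm:main3}
For every $n\ge1$ and $\eps>0$ there are constants $d_0$ and $C$ with the following property. Let $X\subset\PP^N$ be a variety of general type of dimension $n$ and degree $d\ge d_0$ with $|\Bir(X)|\ge\eps d^{n+1}$. Then $X$ is birational to a prime divisor $X'$ in a semi-abelian variety $T$ of dimension $n+1$ such that:
\begin{itemize}
\item[\textup{(i)}] The action of $\Bir(X)$ on $X'$ extends to an action on $T$ by affine automorphisms. The subgroup $A$ of translations has index bounded in terms of $n$ alone.
\item[\textup{(ii)}] $X'$ is the preimage, under the isogeny $T\to T/A$, of a prime divisor $X_0$ with $(X_0^{n+1})\le C$.
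\end{itemize}
\end{thm}

For the Fermat hypersurface, $T$ is a torus, the isogeny is the $d$-th power map, and $X_0$ is a hyperplane. We record the case $n=1$ of the first two theorems.

\begin{cor}
Let $\eta>0$. Let $X$ be an irreducible plane curve of geometric genus $g\ge2$, whose degree $d$ is sufficiently large in terms of $\eta$, and let $\widetilde X$ be its normalization.
\begin{itemize}
\item[\textup{(i)}] $|\Aut(\widetilde X)|\le6d^2$, with equality only if $X$ is projectively equivalent to the Fermat curve of degree $d$.
\item[\textup{(ii)}] If $|\Aut(\widetilde X)|>(4+\eta)d^2$, then $\widetilde X$ is isomorphic to a Fermat curve.
\item[\textup{(iii)}] If $g\ge(\frac14+\eta)d^2$, then $\Aut(\widetilde X)$ is induced by a finite group of plane Cremona transformations.
\end{itemize}
\end{cor}

\begin{rem}
(1) Abelian varieties do occur in Theorem \ref{thm:main3}. Fix an abelian variety of dimension $n+1$ in a projective space, and a smooth ample divisor on it. The preimage of this divisor under multiplication by $k$ has degree proportional to $k^2$, and $(\ZZ/k\ZZ)^{2n+2}$ acts on it faithfully.

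(2) The constant $J$ in Theorem \ref{thm:main1} must depend on $\eps$. Any finite group acts faithfully on some smooth projective variety of dimension $n+1$. Preimages of general hypersurface sections of large degree of the quotient satisfy the volume hypothesis for a fixed $\eps$, after a general projection.

(3) In small degree there are singular exceptions to Theorem \ref{thm:main2} besides the smooth ones listed in \cite{EL} and \cite{YYZ}. The Hurwitz curve of genus $7$ has a plane model of degree $8$, like every non-hyperelliptic curve of that genus, and it has $504>6\cdot8^2$ automorphisms.
\end{rem}

\section{Preliminary results}

\noindent\textbf{Notation and Conventions}

Varieties are reduced and irreducible, and are defined over $\CC$ unless otherwise stated. We always put $m=n+1$. For $\mathbb R$-divisors we write $D\preceq D'$ if $D'-D$ is pseudo-effective. Such an inequality may be intersected with nef divisors. A nef divisor and its pull-backs by birational morphisms are denoted by the same letter. The volume $\Vol$ of a lattice polytope is normalized so that a unimodular simplex of the same dimension has volume one. In particular a point has volume one.

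\medskip

We first recall the general bounds mentioned in the introduction.

\begin{thm}[\cite{Hu}, {\cite[Theorem 1.1]{HMX}}]\label{thm:HMX}
\textup{(1)} A group of automorphisms of a smooth projective curve of genus $g\ge2$ has order $84(g-1)$ or order at most $48(g-1)$.

\textup{(2)} There is a constant $c_n$ such that $|\Bir(X)|\le c_n\vol(X)$ for every variety $X$ of general type of dimension $n$.
\end{thm}

The next three inequalities are due to Khovanskii and Teissier, to Siu, and to Castelnuovo, respectively.

\begin{thm}[{\cite[Section 1.6, Theorem 2.2.15]{L}}, \cite{Ha}]\label{thm:ineq}
Let $D$ and $L$ be nef and big $\QQ$-divisors on a projective variety of dimension $l$.
\begin{itemize}
\item[\textup{(1)}] The sequence $D^{l-j}\cdot L^j$ $(0\le j\le l)$ is positive and log-concave.
\item[\textup{(2)}] $L\preceq l\,\dfrac{D^{l-1}\cdot L}{D^l}\,D$.
\item[\textup{(3)}] A non-degenerate curve of degree $\delta$ in $\PP^N$ $(N\ge2)$ has geometric genus at most $\delta^2/(2(N-1))$.
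\end{itemize}
\end{thm}

Let $X\subset\PP^N$ be of general type, of dimension $n$ and degree $d$. Take a smooth projective model $\widetilde X$ on which $\Bir(X)$ acts regularly, with birational morphisms to $X$ and to the canonical model, which exists by \cite{BCHM}. Let $H$ be the pull-back of a hyperplane and $P$ the pull-back of the canonical divisor of the canonical model. The class of $P$ is nef, big and invariant under $\Bir(X)$. Moreover $P^n=\vol(X)$ and $P\preceq K_{\widetilde X}$.

\begin{lemma}\label{lem:volume}
We have $\vol(X)\le d(d-n-2)^n\le d^{n+1}$. If $\vol(X)\ge\eps d^{n+1}$, then
\[ P\cdot H^{n-1}\ge\eps^{1/n}d^2\quad\text{and}\quad \sigma^*H\preceq\frac{n}{\eps d}\,P\quad\text{for all }\sigma\in\Bir(X). \]
\end{lemma}

\begin{proof}
Put $s_j=P^j\cdot H^{n-j}$, so that $s_0=d$. A general curve section of $X$ has geometric genus $g\le(d-1)(d-2)/2$. By adjunction,
\[ 0<s_1\le K_{\widetilde X}\cdot H^{n-1}=2g-2-(n-1)d\le d(d-n-2). \]
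Log-concavity gives $s_j\le d(s_1/d)^j$. For $j=n$ this proves the upper bound for $\vol(X)$ and the lower bound for $s_1$. For $j=n-1$ it gives $s_{n-1}\le d^n$, so $H\preceq(n/(\eps d))P$ by Theorem \ref{thm:ineq} (2). Now apply $\sigma^*$.
\end{proof}

We also use Weil's regularization theorem and a uniform version of Jordan's theorem.

\begin{thm}[\cite{W}; see \cite{HZ} and {\cite[Section 2]{Ca}}]\label{thm:Weil}
Let $\cG$ be a group of birational transformations of a projective variety, all given by forms of bounded degree in a fixed embedding. Then $\cG$ acts by automorphisms on a smooth projective birational model $Y$, and $\cG\cap\Aut^0(Y)$ has finite index in $\cG$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{MZ}}]\label{thm:Jordan}
Every finite subgroup of a connected algebraic group has an abelian subgroup whose index is bounded in terms of the dimension of the algebraic group.
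\end{thm}

The rest of this section concerns divisors in commutative groups. We write $X_s$ for the translate of a divisor $X$ by a group element $s$.

\begin{lemma}\label{lem:square}
Let $Y$ be a smooth projective equivariant compactification of a connected commutative algebraic group $T$. Let $X\subset Y$ be a prime divisor meeting $T$, whose stabilizer $A\subset T$ is finite. Then the divisors
\[ D_{s,t}=X_s+X_t+X_{-s-t}\qquad(s,t\in T) \]
belong to $|3X|$. The linear system they span defines a morphism $\psi$ on $T$ whose fibers are the cosets of $A$.
\end{lemma}

\begin{proof}
The map $s\mapsto[X_s-X]$ is a morphism from $T$ to the abelian variety $\Pic^0(Y)$ preserving the origin. It is therefore a homomorphism, which proves the first assertion. The points $D_{s,t}\in|3X|$ are fixed by $A$ and form a connected set. Hence their equations lie in a single eigenspace of $A$, and $\psi$ is $A$-invariant.

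A given point of $T$ does not lie on a general $D_{s,t}$, so $\psi$ is a morphism on $T$. Suppose that $\psi(z)=\psi(z')$. For $x\in X\cap T$ put $s=z-x$, and choose $t$ with $z'\notin X_t\cup X_{-s-t}$. Since $D_{s,t}$ contains $z$, it contains $z'$. Hence $z'\in X_s$, that is, $x+z'-z\in X$. Thus $z'-z\in A$.
\end{proof}

Let $T$ be a semi-abelian variety of dimension $m=a+r$, and let $q:T\to Q$ be its abelian quotient, of dimension $a$, with kernel $(\CC^*)^r$. Then $q_*\cO_T=\bigoplus_{u\in\ZZ^r}\cL_u$ with $\cL_u\in\Pic^0(Q)$. The map $q^*:\Pic(Q)\to\Pic(T)$ is surjective, and its kernel consists of the $\cL_u$. So a prime divisor $X\subset T$ has an equation
\[ f=\sum_u f_u,\qquad f_u\in H^0(Q,\cL\otimes\cL_u), \]
for some line bundle $\cL$ on $Q$. Its \emph{Newton polytope} $\Delta$ is the convex hull of $\{u\mid f_u\ne0\}$. The divisor determines $\Delta$ up to translation and $\cL$ up to numerical equivalence. If $a=0$, then $\chi(\cL)=1$.

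\begin{lemma}\label{lem:toric}
Assume that $X$ has finite stabilizer in $T$.
\begin{itemize}
\item[\textup{(1)}] There is a smooth projective equivariant compactification $\overline T$, with finitely many orbits, such that the closure $\overline X$ contains no orbit. The divisor $\overline X$ is nef and big, and $\overline X^m=(X^m)$.
\item[\textup{(2)}] $\Delta$ has dimension $r$, $\cL$ is ample, and $(X^m)=\dfrac{m!}{r!}\Vol(\Delta)\chi(\cL)$.
\item[\textup{(3)}] Suppose that $X$ is the preimage of a prime divisor $X_0$ under an isogeny. Then, for the compactification constructed in \textup{(1)} and every orbit $Z\subset\overline T$, the multiplicities of $\overline X|_Z$ at all points are bounded in terms of $m$ and $(X_0^m)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Choose a smooth projective fan on whose cones the support function of $\Delta$ is linear. Let $\overline T\to Q$ be the associated bundle of toric varieties, and $\cO(\Delta)$ the line bundle on it defined by $\Delta$. Then $f$ extends to a section of $\cO(\Delta)\otimes q^*\cL$. Its restriction to an orbit is the sum of the $f_u$ with $u$ in a certain face of $\Delta$, and this sum is non-zero. So the zero divisor of this section is $\overline X$, and it contains no orbit.

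It follows that the translates of $\overline X$ have no common point, so $\overline X$ is nef. It is big by Lemma \ref{lem:square}. By Kleiman's transversality theorem on each orbit, $m$ general translates meet only in $T$, and transversally.

(2) For $j\ge1$ we have
\[ h^0(\overline T,j\overline X)=\sum_{u\in j\Delta\cap\ZZ^r}h^0(Q,\cL^j\otimes\cL_u). \]
The class of $\cL$ is effective. If it is not ample, it is pulled back from a quotient of $Q$ of smaller dimension, and the summands are uniformly $O(j^{a-1})$. If it is ample, they equal $j^a\chi(\cL)$. Since the left side is asymptotic to $j^m\overline X^m/m!$ and $\overline X^m>0$, the assertion follows.

(3) We may take for $f$ the pull-back of an equation of $X_0$. Let $\Delta_0$ and $\cL_0$ be the polytope and line bundle of $X_0$. By (2), $\Vol(\Delta_0)$ and $\chi(\cL_0)$ are at most $(X_0^m)$. The number $\nu$ of non-zero terms of $f$ is at most the number of lattice points of $\Delta_0$, hence at most $\Vol(\Delta_0)+r$ by Blichfeldt's inequality. As $\cL_0^3$ is very ample, an effective divisor in the class of $\cL_0$ has multiplicity at most $\mu=3^aa!\chi(\cL_0)$ at every point. The same bound holds for each non-zero $f_u$, because isogenies are \'etale.

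Near a point $(y_0,z_0)$ of $Z$, the equation of $\overline X|_Z$ has the form $\sum g_u(y)z^u$. Here $y$ is a local coordinate on $Q$, the $z^u$ are at most $\nu$ distinct monomials on a torus, and each $g_u$ vanishes to order at most $\mu$ at $y_0$. Apply a suitable derivative in $y$ of order at most $\mu$ and put $y=y_0$. We obtain a non-zero Laurent polynomial with at most $\nu$ terms. It has multiplicity less than $\nu$ at $z_0$, by restriction to a general one-parameter coset and the Vandermonde determinant. So the multiplicity in question is less than $\mu+\nu$.
\end{proof}

\section{Birational automorphism groups: extension to an ambient variety}\label{sec:ext}

This section proves Theorem \ref{thm:main1}. We fix $\eps>0$ and a sequence of irreducible hypersurfaces $X_i\subset\PP^m$ of degrees $d_i\to\infty$ with $\vol(X_i)\ge\eps d_i^m$. Put $G_i=\Bir(X_i)$.

Fix a non-principal ultrafilter on the set of indices. The words \emph{almost all} refer to this ultrafilter. Let $\Omega$, $\cK$ and $\cG$ be the ultraproducts of copies of $\CC$, of the fields $\CC(X_i)$, and of the groups $G_i$, respectively. Then $\Omega\subset\cK$, and $\cG$ acts on $\cK$ by $\Omega$-automorphisms. The field $\Omega$ is algebraically closed of characteristic zero and has the cardinality of the continuum. It is thus isomorphic to $\CC$, and theorems on complex varieties apply over it.

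Any finite collection of varieties and morphisms over $\Omega$ is defined over a finitely generated subring $R$. Representatives of generators of $R$ give homomorphisms $R\to\CC$ for almost all $i$, and each non-zero element of $R$ has non-zero image for almost all $i$. A variety $V$ over $\Omega$ therefore specializes to complex varieties $V_i$, and $V(\Omega)$ is the ultraproduct of the sets $V_i(\CC)$. Every property that spreads out from the geometric generic fiber over $R$ holds for almost all $i$. This applies to irreducibility, smoothness, degrees of maps, linear equivalence, ampleness, intersection numbers, and algebraic groups and their actions.

From now on we write $X,G,d$ for $X_i,G_i,d_i$. Statements about them are understood to hold for almost all $i$, and constants implied by $O(\cdot)$ are independent of $i$.

The affine coordinates of $\PP^m$ define elements $x_1,\dots,x_m\in\cK$. They are algebraically independent over $\Omega$, since $d_i\to\infty$. Let $B'\subset\cK$ be a finite extension of $\Omega(x)=\Omega(x_1,\dots,x_m)$. By a \emph{model} of $B'$ we mean a smooth projective variety $Y$ over $\Omega$ with function field $B'$. It has a rational map $\pi:Y\dashrightarrow\PP^m$. Representatives of the coordinates of an affine open subset of $Y$ give a rational map $X\dashrightarrow Y_i$, whose composite with $\pi_i$ is the inclusion of $X$. Thus $X$ is birational to a prime divisor of $Y_i$, which we again denote by $X$.

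\medskip
\noindent\textbf{Observation.} \textit{Let $Y$ be a model and $H_0$ an ample divisor on it.}
\begin{itemize}
\item[(a)] \textit{If $Z\subsetneq Y$ is closed, then $X\not\subset Z_i$.}
\item[(b)] \textit{There is a constant $c$ with $X\preceq cdH_0$ on $Y_i$. In particular $X\cdot H_0^n=O(d)$.}
\end{itemize}
\medskip

Indeed, (a) holds because a non-zero element of $B'$ is represented by non-zero functions on $X$. For (b), pass to a higher model on which $\pi$ is a morphism, and put $L=\pi^*\cO(1)$. There $X$ is a component of a member of $|dL|$. Since $H_0$ is big, $cH_0-L$ is linearly equivalent to an effective divisor for some $c$. Now push forward to $Y_i$.

\begin{prop}\label{prop:ext}
There are a finite extension $B\subset\cK$ of $\Omega(x)$ of degree at most $\eps^{-1/n}$, a model $Y$ of $B$, and an algebraic subgroup $\Gamma\subset\Aut(Y)$ of finite type, with the following properties. The identity component $T$ of $\Gamma$ is commutative, and restriction to $X$ is an isomorphism from the stabilizer of $X$ in $\Gamma_i$ onto $G$.
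\end{prop}

We take for $B$ the subfield of $\cK$ generated over $\Omega$ by all $\sigma^*x_j$ with $\sigma\in\cG$ and $1\le j\le m$. The group $\cG$ preserves $B$. It acts faithfully on $B$, because the coordinates generate $\CC(X)$. In the next two claims we fix finitely many elements $\sigma_0=1,\sigma_1,\dots,\sigma_s$ of $\cG$, and $B'$ denotes the field generated over $\Omega$ by the $\sigma_l^*x_j$.

\begin{claim}\label{cl:trdeg}
$B'$ is a finite extension of $\Omega(x)$.
\end{claim}

\begin{proof}
Let $V_l$ be the $\Omega$-span of $1,\sigma_l^*x_1,\dots,\sigma_l^*x_m$. Put $V=V_0V_1\cdots V_s$, where a product of subspaces means the span of the products of their elements. Fix $t\ge1$ and write $\dim_\Omega V^t=N+1$. The corresponding subspace of $\CC(X)$ has the same dimension.

In the notation of Lemma \ref{lem:volume}, this subspace defines a base point free subsystem of $|tM|$ on $\widetilde X$, where $M=\sum_l\sigma_l^*H$. It maps $\widetilde X$ birationally onto a non-degenerate subvariety of $\PP^N$ of degree $t^nM^n$. By that lemma $M\preceq((s+1)n/(\eps d))P$, whence
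\[ M^n\le cd,\qquad c=\bigl((s+1)n/\eps\bigr)^n. \]
A general curve section of the image is non-degenerate in $\PP^{N-n+1}$. By adjunction, its geometric genus $\gamma$ satisfies
\[ 2\gamma-2\ge K_{\widetilde X}\cdot(tM)^{n-1}\ge t^{n-1}P\cdot H^{n-1}\ge t^{n-1}\eps^{1/n}d^2. \]
Castelnuovo's inequality now gives
\[ N-n\le\frac{(t^nM^n)^2}{2\gamma}\le c^2\eps^{-1/n}\,t^{m}. \]
The constant does not depend on $t$. If $B'$ had transcendence degree greater than $m$, then $V$ would contain $1$ and $m+1$ algebraically independent elements. This would give $\dim V^t\ge\binom{t+m+1}{m+1}$, a contradiction for large $t$.
\end{proof}

\begin{claim}\label{cl:degree}
The degree $e=[B':\Omega(x)]$ is at most $\eps^{-1/n}$.
\end{claim}

\begin{proof}
Take a model $Y$ of $B'$ on which $\pi$ is a morphism, and put $L=\pi^*\cO(1)$. Let $S\subset Y_i$ be the preimage of a general plane, so that $S=Y_i$ if $n=1$. By Bertini's theorem $S$ is a smooth irreducible surface, and $Z=X|_S$ is an integral curve birational to a general plane section of the hypersurface $X$. On $S$ we have $L^2=e$ and $L\cdot Z=d$. Hence $Z^2\le d^2/e$ by the Hodge index theorem.

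Choose $H_0$ such that $H_0-L$ and $H_0-K_Y-(n-1)L$ are ample. Then
\[ K_S\cdot Z=(K_Y+(n-1)L)\cdot L^{n-1}\cdot X\le H_0^n\cdot X=O(d). \]
If $g$ is the geometric genus of $Z$, Lemma \ref{lem:volume} and adjunction give
\[ \eps^{1/n}d^2\le P\cdot H^{n-1}\le2g-2\le Z^2+K_S\cdot Z\le d^2/e+O(d). \]
The claim follows because $d_i\to\infty$.
\end{proof}

The bound in Claim \ref{cl:degree} does not depend on the chosen elements of $\cG$. Therefore $B$ itself is finite over $\Omega(x)$, of degree at most $\eps^{-1/n}$. Write $B=\Omega(b_1,\dots,b_l)$, with the $x_j$ among the $b_j$, and fix representatives of the $b_j$ in $\CC(X)$.

\begin{claim}\label{cl:bounded}
There is an integer $h$ such that, for all $\sigma\in\cG$ and all $j$, the element $\sigma^*b_j$ is a quotient of polynomials of degree at most $h$ in $b_1,\dots,b_l$ over $\Omega$.
\end{claim}

\begin{proof}
For $\sigma\in G_i$, let $h_i(\sigma)$ be the least integer such that every $\sigma^*b_j\in\CC(X_i)$ is a quotient of complex polynomials of at most that degree in $b_1,\dots,b_l$. Choose $\sigma_i$ in the finite group $G_i$ with $h_i(\sigma_i)$ maximal. The element $(\sigma_i)$ of $\cG$ preserves $B$. Hence there is an $h$ with $h_i(\sigma_i)\le h$ for almost all $i$. For these $i$ we have $h_i\le h$ on the whole of $G_i$. Taking ultraproducts of the coefficients proves the claim.
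\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
By Claim \ref{cl:bounded} and Theorem \ref{thm:Weil}, the group $\cG$ acts regularly on a model $Y$ of $B$, and its Zariski closure $\Gamma$ in $\Aut(Y)$ is of finite type. Regard $(\sigma_i)\in\cG$ as a point $(\gamma_i)$ of $\Gamma(\Omega)$. The formulas for the transforms of the $b_j$ show that $\gamma_i$ preserves $X$ and restricts to $\sigma_i$ for almost all $i$.

Hence the restriction map from the stabilizer of $X$ to $G$ is surjective for almost all $i$, since otherwise we could choose each $\sigma_i$ outside its image. If it were not injective for almost all $i$, non-trivial elements of the kernels would define an element $\gamma\ne1$ of $\Gamma(\Omega)$. The fixed locus of $\gamma$ would contradict Observation (a).

We may thus regard $G$ as a subgroup of $\Gamma_i$. By Theorem \ref{thm:Jordan}, applied to $G\cap T_i$, it has an abelian subgroup of index $O(1)$. So $\cG$ has an abelian subgroup of finite index. The closure of that subgroup contains $T$, and therefore $T$ is commutative.
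\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
If the theorem is false for $n$ and $\eps$, choose for each $i$ a counterexample $X_i$ to the statement with $d_0=J=i$. Apply Proposition \ref{prop:ext} to this sequence. For almost all $i$, the variety $Y_i$ satisfies (i), and $G_i\cap T_i$ is a normal abelian subgroup of index at most $[\Gamma:T]\le i$. This is a contradiction. If $\eps>2^{-n}$, then $\pi$ has degree one, which gives the last assertion.
\end{proof}

\section{Birational automorphism groups: the semi-abelian case}\label{sec:semiab}

We now prove Theorem \ref{thm:main3}. A general projection maps an $n$-dimensional variety of general type birationally onto a hypersurface of the same degree. So we consider a sequence of hypersurfaces of general type $X_i\subset\PP^m$ with
\[ d_i\to\infty\quad\text{and}\quad|G_i|\ge\eps d_i^m. \]
By Theorem \ref{thm:HMX} (2), Proposition \ref{prop:ext} applies with $\eps/c_n$ in place of $\eps$. We keep its notation and fix a very ample divisor $H_0$ on $Y$. The group $A=G\cap T_i$ is the full stabilizer of $X$ in $T_i$, and
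\begin{equation}\label{eq:A}
|A|\ge\frac{\eps}{[\Gamma:T]}\,d^m.
\end{equation}

\begin{claim}\label{cl:orbit}
$T$ has a dense orbit in $Y$.
\end{claim}

\begin{proof}
Otherwise, by Rosenlicht's theorem on rational quotients, there is a $T$-invariant function $f\in B\setminus\Omega$. It gives a non-constant $A$-invariant function on $X$. Let $F\subset Y_i$ be the closure of a general fiber of this function on $X$. Since $f$ is a quotient of forms of fixed degree, Observation (b) and B\'ezout's theorem give $\deg F=O(d)$. The group $A$ acts freely on a dense open subset of $F$. If $n=1$, this gives $|A|=O(d)$.

Let $n\ge2$. The components of $F$ are of general type, because $X$ is. Suppose that the $A$-orbit of a component $F_1$ has $\nu$ members. They have the same degree, as $T_i$ is connected. The stabilizer of $F_1$ acts faithfully on it. Hence Theorem \ref{thm:HMX} (2) and Lemma \ref{lem:volume} give
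\[ |A|\le\nu c_{n-1}(\deg F_1)^n\le c_{n-1}(\deg F)^n=O(d^n). \]
In both cases we contradict \eqref{eq:A}.
\end{proof}

As $T$ is commutative and acts faithfully, it acts freely on its dense orbit. We identify this orbit with $T$. The group $\Gamma$ normalizes $T$, so it acts on the orbit by affine automorphisms, and the elements acting by translations are exactly those of $T$. By Observation (a), $X$ meets $T_i$.

\begin{claim}\label{cl:semiab}
$T$ is a semi-abelian variety.
\end{claim}

\begin{proof}
Otherwise $T_i$ contains a subgroup $U$ isomorphic to the additive group $\CC$. Let $\psi:T_i\to\PP^N$ be the non-degenerate morphism of Lemma \ref{lem:square}. Let $M$ be the pull-back of a hyperplane to a resolution of $\psi:Y_i\dashrightarrow\PP^N$. Then $M$ is nef and big, and $M\preceq3cdH_0$ by Observation (b). In particular $M^n\cdot H_0=O(d^n)$.

Let $Z$ be the closure of a general coset of $U$. On this coset $X$ is defined by a monic polynomial $F(z)$, of degree $\delta$ say. Choose divisors $D_{s,t}$ forming a basis of the linear system. Each of them cuts out a divisor of degree $3\delta$ on a general coset. So $\psi$ is given there by polynomials of degree $3\delta$, and $M\cdot Z\le3\delta$. The curves $Z$ cover the variety, so we may intersect Theorem \ref{thm:ineq} (2), for $M$ and $H_0$, with $Z$. This gives
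\[ 0<M^m\le M^m(H_0\cdot Z)\le m(M^n\cdot H_0)(M\cdot Z)\le\delta\cdot O(d^n). \]
In particular $\delta\ge1$.

On the other hand, the restriction of the linear system to the coset contains the polynomials $F(z)F(z+s)F(z-s)$ for all $s\in\CC$. For $0\le j\le\delta$, the coefficient of $s^{2j}$ in $F(z+s)F(z-s)$ has degree exactly $2\delta-2j$ in $z$, since the part of highest total degree is $(z^2-s^2)^\delta$. Hence $N\ge\delta$. The closure of the image of $\psi$ is non-degenerate of dimension $m$, so its degree is at least $\max\{1,N+1-m\}\ge\delta/m$. As $\psi$ has degree $|A|$ onto its image, we get $M^m\ge|A|\delta/m$. Therefore $|A|=O(d^n)$, contrary to \eqref{eq:A}.
\end{proof}

From now on we also write $T$ for $T_i$, and we regard $X$ as a divisor in $T$. Put
\[ T_0=T/A,\qquad X_0=X/A,\qquad W=G/A. \]
Taking linear parts embeds $W$ in the group of automorphisms of the algebraic group $T$, and likewise in that of $T_0$.

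\begin{claim}\label{cl:X0}
$(X^m)=|A|\,(X_0^m)$ and $(X_0^m)=O(1)$.
\end{claim}

\begin{proof}
The equality is clear from the definition. The closures in $Y_i$ of the translates of $X$ all have the same degree $O(d)$. The number of isolated points in an intersection of projective varieties is at most the product of their degrees. So $(X^m)=O(d^m)$, and we conclude by \eqref{eq:A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
The automorphism group of a semi-abelian variety of dimension $m$ acts faithfully on its first integral homology group, a lattice of rank at most $2m$. By Minkowski's theorem its finite subgroups have order bounded in terms of $n$. We take this as the bound for the index in (i).

If the theorem is false, choose counterexamples $X_i$ for $d_0=C=i$ and project them to hypersurfaces. Claims \ref{cl:orbit}, \ref{cl:semiab} and \ref{cl:X0} show that almost all $X_i$ satisfy (i) and (ii), a contradiction.
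\end{proof}

\section{Varieties with birational automorphism groups of maximum order}

In this section we prove Theorem \ref{thm:main2}. We begin with bounds for the actions of $W$ on the toric and abelian parts of $T_0$. For a lattice polytope $\Delta$, let $\Aut(\Delta)$ be the group of affine automorphisms of the lattice in its affine span that preserve $\Delta$.

\begin{lemma}\label{lem:polytope}
A lattice polytope $\Delta$ of dimension $r$ satisfies
\[ |\Aut(\Delta)|\le(r+1)!\Vol(\Delta). \]
If it is not a unimodular simplex, then $|\Aut(\Delta)|\le\frac23(r+1)!\Vol(\Delta)$.
\end{lemma}

\begin{proof}
For a simplex both assertions follow from $|\Aut(\Delta)|\le(r+1)!$. Assume that $\Delta$ is not a simplex, so $r\ge2$, and use induction on $r$. Let $F$ be a facet whose orbit has $\nu$ members. Its stabilizer fixes the barycenter of $\Delta$, and hence acts faithfully on $F$. Thus $|\Aut(\Delta)|\le\nu|\Aut(F)|$. If a vertex is missed by $\nu'$ facets of the orbit, the pyramids over them with that apex show that $\Vol(\Delta)\ge\nu'\Vol(F)$.

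Suppose first that $F$ can be chosen not to be a simplex. Every facet misses at least one of any $r+1$ affinely independent vertices, so we can take $\nu'\ge\nu/(r+1)$. By induction $|\Aut(F)|\le\frac23r!\Vol(F)$, and the result follows.

If all facets are simplices, every facet misses at least two of any $r+2$ vertices. We can then take $\nu'\ge2\nu/(r+2)$, and
\[ |\Aut(\Delta)|\le\tfrac12(r+2)\,r!\Vol(\Delta)\le\tfrac23(r+1)!\Vol(\Delta).\qedhere \]
\end{proof}

For the abelian part we use the following theorem of R\'emond. It relies on the classification of finite simple groups, and we do not need it when $n=1$.

\begin{thm}[\cite{R}]\label{thm:Remond}
The geometric endomorphisms of an abelian variety of dimension $a$ over a field of characteristic zero are all defined over an extension of degree at most $2\alpha(a)6^{a-1}a!$. Here $\alpha(2)=2$, $\alpha(4)=5$, $\alpha(6)=7/6$, and $\alpha(a)=1$ otherwise.
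\end{thm}

\begin{lemma}\label{lem:abelian}
A finite group $W'$ of group automorphisms of a complex abelian variety $Q$ of dimension $a\ge1$ has order at most $w(a)$, where
\[ w(1)=6,\quad w(2)=288,\quad w(3)=2592,\quad w(4)=622080, \]
and $w(a)=12^aa!$ for $a\ge5$.
\end{lemma}

\begin{proof}
We have $w(a)w(b)\le w(a+b)$. This is checked directly for $a+b\le4$, and otherwise follows from $w(a)\le\frac54\,12^aa!$. Since $W'$ preserves the maximal isotypic abelian subvarieties, we may assume that $Q$ is isotypic. Then $E=\End(Q)\otimes\QQ$ is a simple algebra whose center $Z$ is a field. The group $W'\cap Z$ is cyclic, of order $k$ say. Euler's function satisfies $\varphi(k)\le[Z:\QQ]$ and $k\le2\varphi(k)^2$.

If $E=Z$, then $|W'|=k$ and $\varphi(k)\le2a$. So $k\le6$ for $a=1$, and $k\le8a^2\le w(a)$ for $a\ge2$.

Otherwise $a\ge2$, and $H_1(Q,\QQ)$ has dimension at least two over $Z$. Hence $\varphi(k)\le a$. This gives $k\le6,6,12$ for $a=2,3,4$, and $k\le2a^2$ in general. Choose a Galois extension of fields containing $\CC$ with group $W'$, and twist $Q$ by it. The Galois group acts on the endomorphisms of the twist by conjugation. Their field of definition therefore has degree $|W'|/k$. By Theorem \ref{thm:Remond},
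\[ |W'|\le2k\alpha(a)6^{a-1}a!\le w(a), \]
where for $a\ge5$ we use $a^2\le2^a$.
\end{proof}

The next lemma is due to Alzati and Pirola \cite{AP}. We include its short proof.

\begin{lemma}\label{lem:AP}
Let $V$ be a smooth projective variety of dimension $m$ with holomorphic $1$-forms $\omega_1,\dots,\omega_a$ whose wedge product is non-zero. Then every dominant rational map $V\dashrightarrow\PP^m$ has degree $e\ge a+1$.
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_e$ be the fiber over a general point, and identify the cotangent spaces at these points with that of $\PP^m$. Adjoin anticommuting variables $\theta_1,\dots,\theta_a$ to the exterior algebra, and put $z_l=\sum_j\theta_j\wedge\omega_j(y_l)$. These elements commute. The trace of a holomorphic form of positive degree is holomorphic on $\PP^m$, hence zero. So $\sum_lz_l^p=0$ for all $p\ge1$. By Newton's identities the elementary symmetric functions of the $z_l$ vanish, and thus $z_1^e=0$. But $z_1^a\ne0$.
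\end{proof}

We return to the sequence of Section \ref{sec:semiab}. Let $\overline T$ be the compactification given by Lemma \ref{lem:toric} for $X$. It depends on $i$. Fix a model $Y'$ of $B$ that dominates $Y$ and on which $\pi$ is a morphism, and put $L=\pi^*\cO(1)$. Take a smooth projective variety $\widetilde Y$ with birational morphisms $p:\widetilde Y\to\overline T$ and $\widetilde Y\to Y'_i$, compatible with the identification of $T$ with an open subset of $Y_i$. Define
\[ \tau_j=(p^*\overline X)^{m-j}\cdot L^j\qquad(0\le j\le m). \]
This sequence is log-concave, with $\tau_0=(X^m)$ and $\tau_m=e:=\deg\pi$. The following proposition shows that the indeterminacy of $\pi$ on $\overline T$ lowers the degree of $X$ only by a bounded amount.

\begin{prop}\label{prop:tau}
$\tau_n=d+O(1)$.
\end{prop}

\begin{proof}
The strict transform of $X$ has intersection number $d$ with $L^n$. Hence
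\[ \tau_n=d+\sum_E\ord_E(p^*\overline X)\,(E\cdot L^n), \]
where $E$ runs over the $p$-exceptional prime divisors. Choose a dense open subset of $Y'$ that maps isomorphically onto an open subset of the dense orbit. Let $E_1,\dots,E_s$ be the prime divisors in its complement. If $E\cdot L^n\ne0$, then $E$ is not contracted in $Y'_i$, so it is the specialization of some $E_l$. The numbers $E_l\cdot L^n$ do not depend on $i$. It therefore suffices to bound $\ord_E(p^*\overline X)$ for these divisors.

Fix a basis $\xi_1,\dots,\xi_m$ of the invariant vector fields of the semi-abelian variety over $\Omega$. They are rational vector fields on $Y'$. Let $c\ge1$ be such that their poles along the $E_l$ have order at most $c-1$. Then every rational function $f$ on $Y'_i$ satisfies
\[ \ord_E(\xi_jf)\ge\ord_E(f)-c. \]

Let $z$ be a point of $p(E)$, let $Z\subset\overline T$ be its orbit, and let $f$ be a local equation of $\overline X$ at $z$. By Claim \ref{cl:X0} and Lemma \ref{lem:toric} (3), the multiplicity $\mu$ of $f|_Z$ at $z$ is $O(1)$. The fields $\xi_j$ are regular on $\overline T$, are tangent to $Z$, and span its tangent space. So some derivative $\xi_{j_1}\cdots\xi_{j_\mu}f$ is a unit at $z$, and has order zero along $E$. It follows that $\ord_E(p^*\overline X)=\ord_E(f)\le c\mu=O(1)$.
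\end{proof}

\begin{prop}\label{prop:count}
Put $\rho=|G|/((m+1)!\,\tau_n^m)$. Then either $\rho\le2/3$, or there is an integer $k$ such that $X$ is birational to $F_k^n$ and $|G|=(m+1)!\,k^m$.
\end{prop}

\begin{proof}
Let $Q_0$ be the abelian quotient of $T_0$, and put $a=\dim Q_0$ and $r=m-a$. Let $\Delta_0$ and $\cL_0$ be the Newton polytope and line bundle of $X_0$. Lemma \ref{lem:toric} and Claim \ref{cl:X0} give
\begin{equation}\label{eq:G}
|G|=|W||A|=\frac{r!\,|W|}{m!\Vol(\Delta_0)\chi(\cL_0)}\,\tau_0.
\end{equation}
Log-concavity gives
\begin{equation}\label{eq:KT}
\tau_n^m\ge\tau_0\,e^{m-1}.
\end{equation}

There is no non-zero homomorphism from $Q_0$ to a torus, so $W$ embeds in $\GL(r,\ZZ)\times\Aut(Q_0)$. Its image in the first factor preserves $\Delta_0$ up to translation, and hence embeds in $\Aut(\Delta_0)$. For $a\ge1$, Lemmas \ref{lem:polytope} and \ref{lem:abelian} thus give $|W|\le(r+1)!\Vol(\Delta_0)w(a)$. Lemma \ref{lem:AP}, applied to forms pulled back from $Q_0$, gives $e\ge a+1$. Therefore
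\[ \rho\le R(a,r):=\frac{(r+1)!\,r!\,w(a)}{(a+r+1)!\,(a+r)!\,(a+1)^{a+r-1}}\qquad(a\ge1). \]
We distinguish three cases.

\medskip
\noindent\textbf{Case (A):} $a\ge5$, or $a\ge1$ and $r\ge1$.

The number $R(a,r)$ decreases as $r$ increases. For $a\ge5$,
\[ R(a,0)=\frac{12^a}{(a+1)!\,(a+1)^{a-1}}\le R(5,0)=\frac4{15}. \]
Furthermore $R(1,1)=1/2$ and $R(2,1)=4/9$, while $R(3,1)$ and $R(4,1)$ are less than $1/30$. Thus $\rho\le1/2$.

\medskip
\noindent\textbf{Case (B):} $r=0$ and $m=a\in\{2,3,4\}$.

Here $\overline T=T$ is an abelian variety. The divisor $p_*L$ is big, hence ample, and has at least $m+1$ independent sections. So $(p_*L)^m\ge(m+1)!$ by Riemann--Roch. Since $\tau_1=X^{m-1}\cdot p_*L$, Theorem \ref{thm:ineq} (1) on $T$ gives $\tau_1^m\ge\tau_0^{m-1}(m+1)!$. On $\widetilde Y$ it gives $\tau_n^{m-1}\ge\tau_1e^{m-2}$. As $e\ge m+1$, we obtain
\[ \tau_n^m\ge\kappa_m\tau_0,\qquad\text{where }\ \kappa_m^{m-1}=(m+1)!\,(m+1)^{m(m-2)}. \]
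We have $\kappa_2=6$, $\kappa_3>39$ and $\kappa_4>360$. By \eqref{eq:G},
\[ \rho\le\frac{|W|}{(m+1)!\,m!\,\kappa_m\,\chi(\cL_0)}. \]
For $m=3$ this is at most $2592/(24\cdot6\cdot39)<1/2$. For $m=4$ it is at most $622080/(120\cdot24\cdot360)=3/5$.

Let $m=2$. The curve $X_0$ has trivial stabilizer in the abelian surface $T_0$, so its geometric genus $g_0$ is at least two. Adjunction gives $g_0-1\le\chi(\cL_0)$. The group $W$ acts faithfully on $X_0=X/A$. It has no element of order seven, since it embeds in $\GL(4,\ZZ)$. Hence $|W|\le48\chi(\cL_0)$ by Theorem \ref{thm:HMX} (1), and $\rho\le48/72=2/3$.

\medskip
\noindent\textbf{Case (C):} $a=0$.

By \eqref{eq:G} and \eqref{eq:KT} we have $\rho\le|W|/((m+1)!\Vol(\Delta_0))$. By Lemma \ref{lem:polytope} we may assume that $\Delta_0$ is a unimodular simplex and that $W=\Aut(\Delta_0)\simeq S_{m+1}$. After a translation, $T_0$ is then the standard torus of a projective space with coordinates $y_0,\dots,y_m$, and $X_0$ is defined by $y_0+\dots+y_m=0$. The cocharacter lattice of $T_0$ is $\Lambda_0=\ZZ^{m+1}/\ZZ(1,\dots,1)$. That of $T$ is a sublattice $\Lambda$ of index $|A|$, invariant under permutations of the coordinates.

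Such lattices are well known (cf.\ \cite{Cr}). Write $\Lambda=k\Lambda'$ with $\Lambda'\subset\Lambda_0$ and $k$ maximal. The differences $v_s-v_t$ of coordinates of elements $v\in\Lambda'$ have greatest common divisor one. Subtracting from $v$ its image under a transposition gives $(v_s-v_t)(\mathbf e_s-\mathbf e_t)$, where the $\mathbf e_s$ are the standard basis vectors. By symmetry $\Lambda'$ contains all $\mathbf e_s-\mathbf e_t$. Hence, for some divisor $j$ of $m+1$,
\[ \Lambda'=\{v\in\Lambda_0\mid v_0+\dots+v_m\equiv0\pmod j\},\qquad|A|=k^mj. \]
If $j=1$, then $T\to T_0$ is isomorphic to the $k$-th power map. In this case $X$ is birational to $F_k^n$ and $|G|=(m+1)!\,k^m$.

Assume that $j\ge2$. Let $C\subset\widetilde Y$ be the preimage under $\pi$ of the line joining the images of two very general points of $T$. It is a smooth irreducible curve of class $L^n$, and no non-trivial character of $T$ is constant on it. The $y_l$ pull back to sections of $\cO(\overline X)$ without common zeros, since they correspond to the vertices of the Newton polytope. Each of them has $\tau_n$ zeros on $C$, counted with multiplicity. For $z\in C$ put
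\[ v(z)=(\ord_zy_0,\dots,\ord_zy_m). \]
The smallest entry of $v(z)$ is zero. Its class lies in $\Lambda$, because $\ord_z$ takes integer values on the characters of $T$. So the sum of its entries is a multiple of $kj$.

The classes of the $v(z)$ have sum zero. They span $\Lambda_0\otimes\QQ$, since otherwise a non-trivial character would have neither zeros nor poles on $C$. Hence at least $m+1$ of them are non-zero. Adding all entries of all $v(z)$ gives $(m+1)\tau_n\ge(m+1)kj$. Therefore
\[ \rho=\frac{k^mj}{\tau_n^m}\le\frac1{j^{m-1}}\le\frac12.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
We may assume that $\eta<1/3$. We claim that for large $d$ the inequality $|\Bir(X)|>(\frac23+\eta)(m+1)!\,d^m$ implies that, for some $k$, the variety $X$ is birational to $F_k^n$ and $|\Bir(X)|=(m+1)!\,k^m$. Otherwise there is a sequence of counterexamples with $d_i\to\infty$, which we project to hypersurfaces. Section \ref{sec:semiab} applies to it. Propositions \ref{prop:tau} and \ref{prop:count} then give
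\[ |G_i|\le\tfrac23(m+1)!\,(d_i+O(1))^m \]
for almost all $i$, a contradiction.

In the situation of the claim, $k>n+2$ and
\[ k(k-n-2)^n=\vol(X)\le d(d-n-2)^n \]
by Lemma \ref{lem:volume}. Thus $k\le d$. This proves the upper bound and the last assertion of the theorem. The Fermat hypersurface attains the bound.

Suppose finally that equality holds, so that $k=d$. Let $X'\subset\PP^m$ be a general projection of $X$. The holomorphic $n$-forms on a resolution of $X'$ are given by adjoint polynomials, which form a subspace of $H^0(\PP^m,\cO(d-n-2))$. Since $X'$ has the same geometric genus as $F_d^n$, this subspace is the whole space. Hence the canonical map is given on $X'$ by a Veronese embedding, as it is on $F_d^n$. Comparing canonical images, we get $X'\simeq F_d^n$.

This isomorphism preserves $\cO(d-n-2)$. It also preserves $\cO(1)$: for $n\ge2$ the Picard group of a smooth hypersurface has no torsion, and for $n=1$ a smooth plane curve of degree $d\ge4$ has a unique $g^2_d$. The finite birational morphism $X\to X'$ is an isomorphism, because $X'$ is smooth. Thus $(X,\cO_X(1))\simeq(F_d^n,\cO(1))$. As $h^0(F_d^n,\cO(1))=n+2$, the variety $X$ spans a linear subspace $\PP^{n+1}$, in which it is projectively equivalent to $F_d^n$.
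\end{proof}

\end{document}
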